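\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\pa}{\partial}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\gX}{\mathfrak X}
\newcommand{\gx}{\mathfrak x}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\jet}{\operatorname{jet}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The good Boussinesq equation on the circle]
{Blow-up and almost periodicity for the good Boussinesq equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

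\begin{abstract}
We study the good Boussinesq equation on the circle with smooth initial data of arbitrary size. The Cauchy problem is solved by a tau function, which is built from the monodromy matrix of the third order Lax operator and is smooth in the whole $(x,t)$-plane. For real data we prove the following alternative. Either the solution blows up at finitely many points, and near each of them it differs by a bounded term from a self-similar solution given by an Okamoto polynomial, or it exists for all positive times and converges to an almost periodic solution. Every finite collection of blow-up points and profiles occurs.
\end{abstract}

\maketitle

\section{Introduction and main results}

We consider the Cauchy problem
\begin{equation}\label{Bq}
p_t=q_x,\qquad q_t=-\tfrac13(p_{xx}+4p^2)_x,\qquad (p,q)|_{t=0}=(p^0,q^0),
\end{equation}
where $p^0,q^0\in C^\infty(\T)$, $\T=\R/\Z$. Eliminating $q$ gives the good Boussinesq equation $3p_{tt}+p_{xxxx}+4(p^2)_{xx}=0$. The system \eqref{Bq} is the compatibility condition $L_t=[B,L]$ for
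\begin{equation}\label{Lax}
L\psi=\lambda\psi,\quad \psi_t=B\psi,\qquad
L=\pa^3+p\pa+\pa p+q,\quad B=\pa^2+\tfrac43p.
\end{equation}
Let $M(\lambda)$ be the monodromy matrix of the equation $Ly=\lambda y$ at $t=0$. The curve $\det(M(\lambda)-\kappa)=0$ in $\C^2$ is called the spectral curve.

McKean \cite{McK} developed the spectral approach to \eqref{Bq} for small smooth data. In this approach the solution is parameterized by the eigenvalues of the three-point problem $y(0)=y(1)=y(2)=0$ for $L$. Badanin and Korotyaev \cite{BK21} found the asymptotics of these eigenvalues for coefficients of any size. They also showed by an example that the low eigenvalues can collide and leave the real axis, which obstructs the integration for large data. Later they solved the related inverse problems near $p=q=0$ \cite{BK24a}, \cite{BK24b}. Bondarenko \cite{Bo} studied a two-spectra inverse problem without smallness, for the operator with $iq$ in place of $q$. For the finite-gap case see \cite{Kr}, \cite{DGU}. Sharp local well-posedness is due to Kishimoto \cite{Ki}. Global well-posedness for small rough data was recently proved by Chen and Shan \cite{CS} and, on the line, by Harrop-Griffiths \cite{HG}.

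Large solutions can blow up, as was shown by Kalantarov and Ladyzhenskaya \cite{KL}, see also \cite{Sa}. Their concavity argument does not describe the singularity. Explicit collapsing solitons are discussed in \cite{FST}, \cite{BZ}. To our knowledge, neither the blow-up of a general solution nor the behavior of a general large global solution on the circle has been described. We describe both.

Our first result is a formula for the solution.

\begin{theorem}\label{T1}
Let $p^0,q^0\in C^\infty(\T)$ be complex-valued, and let $\tau$ be the Fredholm determinant \eqref{tau} for the spaces \eqref{Wn} defined by $M$. Then $\tau\in C^\infty(\R^2)$. Its zero set is 1-periodic in $x$, does not meet the line $t=0$, and meets each line $t=\mathrm{const}$ in a discrete set. Outside this set the functions
\begin{equation}\label{pq}
p=\tfrac32\pa_x^2\log\tau,\qquad q=\tfrac32\pa_x\pa_t\log\tau
\end{equation}
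are 1-periodic in $x$ and satisfy \eqref{Bq}. If \eqref{Bq} has a smooth solution on $\T\times I$, where $I\ni0$ is an interval, then $\tau$ has no zeros in $\R\times I$ and the solution is given by \eqref{pq}.
\end{theorem}

Thus the lifespan $t_*\in(0,\infty]$ of the smooth solution is the first positive time at which $\tau$ has a zero, and \eqref{pq} continues the solution beyond $t_*$.

Introduce the polynomials $h_j(x,t)$ by $e^{xz+tz^2}=\sum_{j\ge0}h_jz^j$. For integers $a,b\ge0$ put
\begin{equation}\label{Kab}
\cK_{a,b}=\{1,4,\dots,3a-2\}\cup\{2,5,\dots,3b-1\},
\end{equation}
and let $Q_{a,b}(x,t)$ be the Wronskian in $x$ of the $h_j$, $j\in\cK_{a,b}$, with $Q_{0,0}=1$. These are the generalized Okamoto polynomials, see \cite{NY}. They are known to give rational solutions of the Boussinesq equation \cite{Cl}. We need the Okamoto polynomials $Q_r=Q_{r,r}$, $r\ge1$. Up to constant factors
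$$
Q_1=x^2-2t,\qquad Q_2=x^6-10x^4t+20x^2t^2-40t^3.
$$
The polynomial $Q_r$ is homogeneous of weight $r(r+1)$, where $x$ has weight 1 and $t$ has weight 2. It has no zeros in the half-plane $t\le0$ except the origin. Put
$$
p^{[r]}=\tfrac32\pa_x^2\log Q_r,\qquad q^{[r]}=\tfrac32\pa_x\pa_t\log Q_r.
$$

\begin{theorem}\label{T2}
Let $p^0,q^0\in C^\infty(\T)$ be real and let $t_*<\infty$. Then there are distinct points $x_1,\dots,x_J\in\T$, $J\ge1$, and integers $r_1,\dots,r_J\ge1$ with the following properties. The solution extends smoothly to $\T\times[0,t_*]$ with the points $(x_j,t_*)$ removed. Near each of these points
\begin{equation}\label{prof}
\begin{aligned}
p(x,t)&=p^{[r_j]}(x-x_j,t-t_*)+O(1),\\
q(x,t)&=q^{[r_j]}(x-x_j,t-t_*)+O(\varrho^{-1}),
\end{aligned}
\end{equation}
where $t\le t_*$ and $\varrho=|x-x_j|+\sqrt{t_*-t}$. These asymptotics may be differentiated, and $\pa_x^\alpha\pa_t^\beta$ multiplies the error bounds by $\varrho^{-\alpha-2\beta}$. In particular,
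$$
\lim_{t\uparrow t_*}(t_*-t)\|p(\cdot,t)\|_\infty=\max_j\|p^{[r_j]}(\cdot,-1)\|_\infty,
$$
$$
p(x,t_*)=-\frac{3r_j(r_j+1)}{2(x-x_j)^2}+O(1)\quad\text{as }x\to x_j.
$$
\end{theorem}

The list of singularities cannot be reduced.

\begin{theorem}\label{T3}
For any distinct $x_1,\dots,x_J\in\T$ and any integers $r_1,\dots,r_J\ge1$ there exist real $p^0,q^0\in C^\infty(\T)$ such that $t_*<\infty$ and Theorem \ref{T2} holds with exactly these points and integers.
\end{theorem}

The last result describes all the remaining solutions.

\begin{theorem}\label{T4}
Let $p^0,q^0\in C^\infty(\T)$ be real and let $t_*=\infty$. Then there is a real smooth solution $(p_+,q_+)$ of the Boussinesq system on $\T\times\R$ such that, for every $k$, it is an almost periodic function of $t$ with values in $C^k(\T)^2$ and
\begin{equation}\label{ap}
\|(p-p_+)(\cdot,t)\|_{C^k}+\|(q-q_+)(\cdot,t)\|_{C^k}=O(t^{-1})
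\end{equation}
as $t\to+\infty$. If the spectral curve is nonsingular, then $(p,q)=(p_+,q_+)$.
\end{theorem}

\noindent{\bf Remark.}
1) In particular, every blow-up has the self-similar rate, and all Sobolev norms of a global solution stay bounded. The same results hold for negative times. Hence a real solution with a nonsingular spectral curve is either almost periodic or blows up in both directions of time.

2) In general $p\ne p_+$. The solution
$$
p=2\pi^2+\tfrac32\pa_x^2\log\big(1+e^{-4\pi^2t}\cos2\pi x\big)
$$
is smooth for $t>0$ and tends to a constant. Its time reversal blows up at $(\frac12,0)$ with $r=1$.

3) The determinant, the Baker function and the expansion in Schur functions are ideas of Sato and of Segal and Wilson \cite{SW}. Their theory uses one circle and gives solutions meromorphic in $x$, so it does not cover general smooth data. We adapt it to infinitely many shrinking circles. For related determinants on other contours see \cite{CGL}, \cite{KKZ}. Zeros of tau functions and continuation through them were studied in other settings in \cite{AvM}, \cite{Bi}. Theorem \ref{T4} uses linearization by an Abelian integral, as in \cite{Kr} and in the work of McKean and Trubowitz \cite{MT} on the KdV equation.

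4) We treat only $C^\infty$ data, and we do not claim that the rate in \eqref{ap} is optimal.

\medskip

Section \ref{S2} outlines the proofs. Section \ref{S3} deals with the Floquet solutions at high energy, and Section \ref{S4} with the tau function. Theorem \ref{T1} is proved in Section \ref{S5}, Theorems \ref{T2} and \ref{T3} in Section \ref{S6}, and Theorem \ref{T4} in Section \ref{S7}.

\section{Sketch of proofs}\label{S2}

\subsection{The determinant}
Put $\lambda=z^3$. The Floquet solution that behaves like $e^{xz}$ is holomorphic outside a large disc and a sequence of pairs of small discs. We do not follow the branch points and eigenvalues inside the discs. We only record a subspace $W_n$ of functions on each boundary. The flow multiplies $W_n$ by $e^{-xz-tz^2}$. The two small discs of a pair have complex conjugate centers and radius of order $1/|n|$. Therefore this factor is uniformly comparable to a constant on each pair, and $\tau$ is defined for all real $x,t$.

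\subsection{Singularities}
The spaces $W_n$ are invariant under multiplication by $z^3$. This forces the leading Taylor term of $\tau$ at any zero to be one of the $Q_{a,b}$. Before the first blow-up a real $\tau$ has constant sign, and this leaves only $a=b$.

\subsection{Large times}
We replace $z^2$ by an Abelian integral with imaginary periods. The flow then becomes linear on a compact space, the product of a torus and a finite-dimensional Grassmannian. The latter accounts for the singular points of the spectral curve. Every nonconstant $Q_{a,b}$ changes sign in the plane, so zeros of a real $\tau$ survive small real perturbations. Hence no limit point of a global trajectory is singular, and Theorem \ref{T4} reduces to linear algebra.

\section{Floquet solutions}\label{S3}

\subsection{High energy asymptotics}
In this section $p,q\in C^\infty(\T)$ are complex and independent of $t$. We write $\mathbf y=(y,y',y'')^\top$. Let $\Phi(x,\lambda)$ be the fundamental matrix of $Ly=\lambda y$ for these vectors, with $\Phi(0,\lambda)=1$. It is entire in $\lambda$, $\det\Phi=1$ and $M=\Phi(1,\cdot)$. Put
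$$
\omega=e^{2\pi i/3},\qquad \nu=\frac{2\pi}{\sqrt3},\qquad p_0=\int_0^1p\,dx,\qquad \rho=1+|p_0|.
$$
For a large integer $N$ put $R=\nu(N+\frac12)$, $D_0=\{|z|<R\}$, and
$$
d_n=\{\zeta:|\zeta-\nu n|<\rho/|n|\},\qquad D_n=\omega d_n\cup\omega^2d_n,\qquad |n|>N.
$$
The index $n$ always runs over $\{0\}\cup\{|n|>N\}$. Let $\Sigma_n=\pa D_n$, oriented counterclockwise, and $\Sigma=\bigcup\Sigma_n$. For $n\ne0$ we write $\Sigma_n^\pm=\omega^{\pm1}\pa d_n$ and use the coordinate $\zeta=\omega^{\mp1}z$ on $\Sigma_n^\pm$. Let $\Omega$ be the complement of $\bigcup\overline{D_n}$. Let $\Omega'$ be the set $|z|\ge R-1$ with the concentric open discs of radius $\rho/(2|n|)$ in the $D_n$ removed. Note that $\overline{d_n}\subset\Omega$. A sequence is rapidly decreasing if it is $O(|n|^{-K})$ for every $K$.

The equation $Ly=z^3y$ has a formal solution $e^{xk(z)}\varphi(x,z)$, where $\varphi=1+\sum_{j\ge1}\varphi_j(x)z^{-j}$ is 1-periodic and $\varphi(0,z)=1$. Its logarithmic derivative $\chi$ is found recursively from
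$$
\chi''+3\chi\chi'+\chi^3+2p\chi+p'+q=z^3,
$$
and $k=\int_0^1\chi\,dx$. This gives
\begin{equation}\label{chi}
\chi=z-\frac{2p}{3z}+\frac{p'-q}{3z^2}+\dots,\qquad
\chi'+\chi^2+\frac43p=z^2-\frac{2q}{3z}+\dots
\end{equation}

\begin{lemma}\label{LFl}
Let $N$ be large enough. For $z\in\Omega'$ the matrix $M(z^3)$ has a simple eigenvalue $\kappa(z)$ with an eigenvector $m(z)=(1,m_1,m_2)^\top$. Both are holomorphic and have the asymptotic series
\begin{equation}\label{asm}
\kappa e^{-z}\sim e^{k(z)-z},\qquad m_1\sim\chi(0,z),\qquad m_2\sim(\chi'+\chi^2)(0,z)
\end{equation}
as $z\to\infty$ in $\Omega'$. It is the only eigenvalue satisfying $|\kappa e^{-z+2p_0/(3z)}-1|\le|z|^{-3/2}$. If $z,\omega z,\omega^2z\in\Omega'$, then the three values $\kappa(\omega^jz)$ are distinct. All this is uniform on bounded sets of $(p,q)\in C^\infty(\T)^2$ with a given $p_0$.
\end{lemma}

\noindent{\bf Proof.}
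Fix $K\ge4$. A long enough truncation $y_K=e^{xk_K}\varphi_K$ of the formal solution satisfies $(L-z^3)y_K=O(z^{2-K})e^{xk_K}$. Put $\Lambda_j=k_K(\omega^jz)$ and $\Lambda=\operatorname{diag}(\Lambda_0,\Lambda_1,\Lambda_2)$. Let $U(x,z)$ be the 1-periodic matrix with the columns $e^{-x\Lambda_j}\mathbf y_K(x,\omega^jz)$. The substitution $\mathbf y=Uv$ gives
\begin{equation}\label{sysv}
v'=(\Lambda+O(z^{-K}))v.
\end{equation}
By Birkhoff's method (see \cite[Sect.~4]{BK21}) this system has a fundamental matrix $X(x)e^{x\Lambda}$ with $X=1+O(z^{-K})$ on $[0,1]$. Indeed, integrating the equation for $X_{ij}$ from the endpoint for which the exponential kernel is at most 1 in modulus, we get a contraction.

The vector $U(0)X(0)w$ is an eigenvector of $M$ with eigenvalue $\kappa$ iff
\begin{equation}\label{eig}
e^\Lambda w=\kappa X(1)^{-1}X(0)w=\kappa(1+O(z^{-K}))w.
\end{equation}
For $z\in\Omega'$ the distance from $(1-\omega^{\pm1})z$ to $2\pi i\Z$ is at least $(\pi\rho+o(1))/|z|$. The difference $\Lambda_0-\Lambda_j-(1-\omega^j)z$ is at most $(2|p_0|/\sqrt3+o(1))/|z|$ in modulus. Hence $|e^{\Lambda_j-\Lambda_0}-1|\ge c/|z|$ for $j=1,2$.

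Apply Gershgorin's theorem to $e^{-\Lambda}X(1)^{-1}X(0)$, whose eigenvalues are the numbers $1/\kappa$. Exactly one eigenvalue $\kappa$, counted with multiplicity, equals $e^{\Lambda_0}(1+O(z^{-K}))$. Each of the others equals $e^{\Lambda_j}(1+O(z^{-K}))$ with $j=1$ or $2$. For the first one \eqref{eig} gives
$$
(1+|e^{\Lambda_j-\Lambda_0}|)\,|w_j|=O(z^{1-K})|w_0|,\qquad j=1,2.
$$
Therefore the eigenvector can be normalized as stated, and
\begin{equation}\label{Fl}
\Phi(x,z^3)m(z)=e^{x\Lambda_0}U(x,z)\big((1,0,0)^\top+O(z^{1-K})\big),\qquad x\in[0,1].
\end{equation}
The uniqueness assertion follows from the separation of the eigenvalues. It shows that $\kappa$ does not depend on $K$, which gives \eqref{asm}. Since $\kappa$ is simple, $\kappa$ and $m$ are holomorphic.
\qed

\subsection{Spectral subspaces}
Let $H_n=L^2(\Sigma_n)$, where each circle has measure 1. Let $H_n^+$ be the Hardy space of $D_n$ and $H_n^-$ its orthogonal complement, with the projections $P_n^\pm$. We denote the trace norm by $\|\cdot\|_1$.

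\begin{lemma}\label{Lgr}
Let $J_n$, $n\ne0$, be bounded maps from Hilbert spaces into $H_n$. Assume that

a) for every $K$ and large $|n|$ we have $J_n=J_n^K+O(|n|^{-K})$, where the $J_n^K$ are isomorphisms onto $H_n^+$ with uniformly bounded inverses,

b) each function $J_nv$ continues holomorphically to the concentric circles of half the radius, where its $L^2$-norm is at most $C\|v\|$.

\noindent Then for large $|n|$ the map $J_n$ is injective and its range is the graph of an operator $H_n^+\to H_n^-$. The trace norms and the $L^2\to L^\infty$ norms of these operators are rapidly decreasing.
\end{lemma}

\noindent{\bf Proof.}
By a), $P_n^+J_n$ has a uniformly bounded inverse. The operator in question is $P_n^-J_n(P_n^+J_n)^{-1}$. The Fourier coefficients with index $-j$ of its value at a unit vector are bounded by $C_K\min(|n|^{-K},2^{-j})$. It remains to sum over $j$.
\qed

\medskip

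Introduce the spaces
\begin{equation}\label{Wn}
W_n=\{\ba(z^3)m(z)|_{\Sigma_n}\}\subset H_n,
\end{equation}
where $\ba$ runs over the row vectors of Hardy class in the image of $D_n$ under $\lambda=z^3$. Since $\kappa\,\ba m=\ba Mm$, we have
\begin{equation}\label{inv}
z^3W_n\subset W_n,\qquad \kappa W_n=W_n.
\end{equation}
For $\zeta\in\overline{d_n}$ let $l(\zeta)$ be the left eigenvector of $M(\zeta^3)$ for $\kappa(\zeta)$, normalized by $l(\zeta)m(\zeta)=1$. It is holomorphic, and on $\pa d_n$
\begin{equation}\label{left}
l(\zeta)m(\omega\zeta)=l(\zeta)m(\omega^2\zeta)=0.
\end{equation}

\begin{lemma}\label{LW}
If $N$ is large enough, then $W_n=(1+A_n)H_n^+$, where the operators $A_n:H_n^+\to H_n^-$ are of trace class and $\|A_n\|_1$ is rapidly decreasing.
\end{lemma}

\noindent{\bf Proof.}
Let $n=0$. Each $u\in H_0^+$ is an orthogonal sum $a_0(z^3)+a_1(z^3)z+a_2(z^3)z^2$. The map $J_0u=a_0+a_1m_1+a_2m_2$ has the range $W_0$, and $\|J_0u-u\|\le CR^{-2}\|u\|$ by \eqref{asm}. So $W_0$ is the graph of $P_0^-J_0(P_0^+J_0)^{-1}$. This operator is of trace class, since $m$ is holomorphic in $R-1\le|z|\le R$.

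Let $n\ne0$. By \eqref{left} and \eqref{asm}, the last component of $l$ equals $(1+o(1))/(3\zeta^2)$ on $\pa d_n$. By the maximum principle the same holds in $d_n$. Thus \eqref{left} expresses $m_2$ on $\Sigma_n$ through $1$ and $m_1$ with coefficients holomorphic in $\overline{d_n}$. Hence $W_n$ is the range of $J_n(\alpha,\beta)=\alpha(\zeta)+\beta(\zeta)m_1(z)/\zeta$, where $\alpha,\beta$ are of Hardy class in $d_n$. Define $J_n^K$ by replacing $m_1$ with a partial sum of its series. Since $m_1/\zeta=\omega^{\pm1}+O(n^{-2})$ near $\Sigma_n^\pm$, Lemma \ref{Lgr} applies.
\qed

\section{The tau function}\label{S4}

\subsection{Definition}
We need more general families of spaces than \eqref{Wn}. Put $f^*(z)=\overline{f(\bar z)}$.

\begin{definition}
A frame is a sequence of trace class operators $A_n:H_n^+\to H_n$ such that each $1+A_n$ is injective and $\|A_n\|_1$ is rapidly decreasing. It defines the family $W$ of closed spaces $W_n=(1+A_n)H_n^+$. This family is admissible if $z^3W_n\subset W_n$ for all $n$, and real if all $W_n$ are invariant under $f\mapsto f^*$.
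\end{definition}

The family \eqref{Wn} is admissible, and it is real if $p,q$ are real. Put
$$
g=e^{xz+tz^2},\qquad G_n(x,t)=g^{-1}A_ng:H_n^+\to H_n,\qquad G=\oplus G_n.
$$
The values of $xz+tz^2$ at the two centers $\omega^{\pm1}\nu n$ have equal real parts, and this function varies by $O(|x|+|t|)$ on each of the two discs. Hence $G_n$ and all its derivatives in $(x,t)$ have rapidly decreasing trace norms, locally uniformly on $\R^2$.

For $F=(F_n)$, $F_n\in H_n$, with rapidly decreasing norms put
$$
PF(z)=\frac1{2\pi i}\int_\Sigma\frac{F(\xi)d\xi}{\xi-z},\quad z\in\bigcup D_n,
\qquad
\cC F(z)=\frac1{2\pi i}\int_\Sigma\frac{F(\xi)d\xi}{z-\xi},\quad z\in\Omega.
$$
Then $F=PF+\cC F$ on $\Sigma$. The blocks $H_n\to H_{n'}^+$ of $P$ are uniformly bounded, because the circles are uniformly separated.

For $k\ge1$ let $\cH_k$ be the Hilbert space of sequences $u_n\in H_n^+$ with $\sum(1+|n|)^{-2k}\|u_n\|^2<\infty$. The union $\cH=\bigcup\cH_k$ contains the polynomials. The operator $PG$ maps $\cH$ into $\cH_1$, is of trace class in each $\cH_k$, and is smooth in $(x,t)$ in the trace norm. Define
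\begin{equation}\label{tau}
\tau(x,t)=\det T(x,t),\qquad T=1+PG.
\end{equation}
This function is the limit in $C^\infty(\R^2)$ of the determinants of the finite sections $|n|\le N'$. In particular, it does not depend on $k$.

Another frame of $W$ has the form $1+A_n'=(1+A_n)Z_n$, where $Z_n$ is invertible and $\|Z_n-1\|_1$ is rapidly decreasing. It replaces $T$ by $Tg^{-1}Zg$ and multiplies $\tau$ by the constant $\prod\det Z_n\ne0$. So the zeros of $\tau$ and the functions \eqref{pq} depend only on $W$. If $W$ is real, then conjugation by $*$ gives another frame. Hence in this case $\tau$ is real up to a constant factor.

\subsection{Orders}
Let $W$ be admissible and fix $(x,t)$. Denote by $V=V(x,t)$ the space of functions $f$, holomorphic in $\Omega$ and of Hardy class near each circle, such that

1) $gf|_{\Sigma_n}\in W_n$ for all $n$,

2) the norms of $f$ in $H_n$ and the maxima of $|f|$ on the circles $|z|=\nu(j+\frac12)$, $j>N$, grow at most polynomially.

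\noindent Clearly $z^3V\subset V$. Put $\N_0=\{0,1,\dots\}$ and
$$
S_{a,b}=(\N_0\setminus\cK_{a,b})-(a+b).
$$

\begin{lemma}\label{LV}
i) The map $u\mapsto f=Tu+\cC Gu$ is a bijection of the space $\{u\in\cH:Tu\text{ is a polynomial}\}$ onto $V$. As $z\to+\infty$,
\begin{equation}\label{exp}
f\sim Tu+\sum_{j\ge0}\ell_j(u)z^{-j-1},\qquad \ell_j(u)=\frac1{2\pi i}\int_\Sigma\xi^j\,Gu\,d\xi.
\end{equation}

ii) If $f\ne0$, then this series is not zero. Call its highest exponent the order of $f$. The set $S(x,t)$ of all orders equals $S_{a,b}$ for some $a,b\ge0$. Moreover, $\tau(x,t)\ne0$ iff $S(x,t)=\N_0$.
\end{lemma}

\noindent{\bf Proof.}
i) The function $f$ has the boundary values $u+Gu$. So it belongs to $V$ and determines $u$. Conversely, each $f\in V$ equals $u+Gu$ on $\Sigma$ for some $u\in\cH$. Then $f-\cC Gu=Tu$ on $\Sigma$. Hence $f-\cC Gu$ extends to an entire function, which is a polynomial by 2). Expanding the Cauchy kernel we obtain \eqref{exp}.

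ii) Let $d=\dim\ker T<\infty$. The functions in $V$ without a polynomial part form a space of dimension $d$. If $f\ne0$ had zero series, then all $z^{3j}f$ would lie in this space, which is impossible. Thus $S$ contains exactly $d$ negative numbers.

The nonnegative orders are the degrees of the polynomials in the range of $T$. We show that exactly $d$ degrees are missing. A functional $\ell$ on $\cH_k$ annihilating the range satisfies $\ell=-\ell PG$, so its components $\ell|_{H_n^+}$ are rapidly decreasing. These functionals form a space of dimension $d$, independent of $k$. It suffices to prove that its subspace $\mathcal L$, consisting of those that also annihilate all polynomials, is trivial.

Let $\ell\in\mathcal L$, $u\in H_n^+$ and $F=u+G_nu$, so that $Tu=PF$. By admissibility $z^3F=u'+G_nu'$ for some $u'\in H_n^+$. Moreover, $z^3PF-P(z^3F)$ is a polynomial. Hence $\ell(z^3Tu)=\ell(Tu')=0$. Thus $\ell\mapsto\ell\circ z^3$ maps $\mathcal L$ into itself. If $\mathcal L\ne0$, then some nonzero $\ell\in\mathcal L$ satisfies $\ell\circ(z^3-c)=0$ with $c\in\C$. But $z^3-c$ is invertible on $H_n^+$ for large $|n|$, so $\ell$ has finitely many nonzero components. By Runge's theorem the polynomials are dense in any finite sum of the $H_n^+$. Then $\ell=0$, a contradiction.

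Let $-e=\min S$. By the two counts, $\N_0\setminus(S+e)$ has $e$ elements. The set $S+e$ contains $0$ and is invariant under adding 3. So its complement in $\N_0$ is $\cK_{a,b}$ with $a+b=e$. Finally, $\tau\ne0$ iff $d=0$.
\qed

\subsection{Taylor expansion}
For a partition $\mu$ let $s_\mu=\det(h_{\mu_i-i+j})$ be the Schur function, and let $\mu'$ be the conjugate partition. We use the following standard facts \cite[Ch.~I]{Ma}. The polynomial $s_\mu(x,t)$ is homogeneous of weight $|\mu|$. Moreover, $s_\mu(x,0)=cx^{|\mu|}$ with $c\ne0$, and $s_\mu(x,-t)=s_{\mu'}(x,t)$. In the Frobenius notation $\mu=(i_1,\dots,i_e|j_1,\dots,j_e)$ we have
\begin{equation}\label{hook}
s_\mu=\det\big(s_{(i_\alpha|j_\beta)}\big),\qquad
\frac{g(z)}{g(\xi)}=1+(z-\xi)\sum_{i,j\ge0}(-1)^js_{(i|j)}z^i\xi^j.
\end{equation}
Introduce the set
$$
S_\mu=(\N_0\setminus\{i_\alpha\})\cup\{-j_\beta-1\}=\Z\setminus\{\mu_i-i:i\ge1\}.
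$$
Its elements in increasing order are $\delta_i(\mu)=i-1-\mu_i'$, $i\ge1$. Each $S_{a,b}$ equals $S_\mu$ for a unique $\mu$. Since $\pa_xh_j=h_{j-1}$, for this $\mu$ we have $s_\mu=\pm Q_{a,b}$.

\begin{lemma}\label{LT}
Let $W$ be admissible and $(x_0,t_0)\in\R^2$.

i) The Taylor series of $\tau(x_0+x,t_0+t)$ has the form $\sum_\mu c_\mu s_\mu(x,t)$. Here $c_\mu=0$ iff there is a nonzero $f\in V(x_0,t_0)$ whose series \eqref{exp} contains no power $z^j$ with $j\in S_\mu$.

ii) Let $S(x_0,t_0)=S_{a,b}=S_{\mu^0}$. Then $c_{\mu^0}\ne0$, and $c_\mu\ne0$ implies $\delta_i(\mu)\le\delta_i(\mu^0)$ for all $i$. In particular,
\begin{equation}\label{lead}
\tau(x_0+x,t_0+t)=c\,Q_{a,b}(x,t)+\text{terms of higher weight},\qquad c\ne0.
\end{equation}
\end{lemma}

\noindent{\bf Proof.}
i) Take $G,T,\ell_j$ at the point $(x_0,t_0)$, and consider first a finite section. There multiplication by $g$ is bounded and invertible, so
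$$
\tau(x_0+x,t_0+t)=\det(1+gPg^{-1}G).
$$
The operator $gPg^{-1}-P$ has the entire kernel $(g(z)/g(\xi)-1)/(2\pi i(\xi-z))$. By \eqref{hook},
\begin{equation}\label{fin}
\tau(x_0+x,t_0+t)=\det\Big(T-\sum_{i,j\ge0}(-1)^js_{(i|j)}\,z^i\,\ell_j(\cdot)\Big).
\end{equation}
Modulo terms of any given weight, this is a perturbation of $T$ of finite rank. If $T$ is invertible, we factor it out and apply the Cauchy--Binet formula and the first identity in \eqref{hook}. We obtain the series $\sum c_\mu s_\mu$ with
\begin{equation}\label{bord}
c_\mu=\pm\det T\cdot\det\big(\ell_{j_\beta}(T^{-1}z^{i_\alpha})\big)
=\pm\det\begin{pmatrix}T&(z^{i_\alpha})\\ (\ell_{j_\beta})&0\end{pmatrix}.
\end{equation}
The last operator acts in $\cH_k\oplus\C^e$ with $k$ large and is the identity plus a trace class operator. By continuity, the expansion with these bordered determinants holds for noninvertible $T$ as well. The Taylor coefficients and the bordered determinants converge as the section grows. So the expansion holds in general.

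Thus $c_\mu=0$ iff there is $u\ne0$ such that $Tu$ is a combination of the $z^{i_\alpha}$ and all $\ell_{j_\beta}(u)$ vanish. By \eqref{exp} this is the stated condition.

ii) A nonzero $f\in V$ has a nonzero coefficient at its order, which lies in $S_{\mu^0}$. So $c_{\mu^0}\ne0$. The functions of order at most $\delta_i(\mu^0)$ form, together with zero, a space of dimension $i$. If $c_\mu\ne0$, then $S_\mu$ must contain at least $i$ numbers not exceeding $\delta_i(\mu^0)$. This is the required inequality. It gives $|\mu|>|\mu^0|$ unless $\mu=\mu^0$.
\qed

\subsection{The associated solution}
If $\tau(x,t)\ne0$, then $V(x,t)$ contains a unique function
\begin{equation}\label{Baker}
f(x,t,z)=1+\cC GT^{-1}1\sim1+w(x,t)z^{-1}+\dots
\end{equation}
The term of weight 1 in \eqref{fin} gives
\begin{equation}\label{w}
w=\ell_0(T^{-1}1)=-\pa_x\log\tau.
\end{equation}

\begin{lemma}\label{LD}
Let $W$ be admissible.

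i) On the set $\tau\ne0$ the functions \eqref{pq} satisfy the Boussinesq system, and $\psi=gf$ satisfies \eqref{Lax} with $\lambda=z^3$.

ii) Let $\gamma^{\pm1}$ be holomorphic in a neighborhood of $\overline\Omega$ and bounded on $\overline\Omega$, and let $\gamma\sim1+\sum_{j\ge1}\gamma_jz^{-j}$ as $z\to+\infty$. If $\gamma W$ has a frame, then the families $W$ and $\gamma W$ give the same zeros of $\tau$ and the same functions $p,q$.

iii) If $h$ is holomorphic near $\Sigma_0$, then $e^hW_0=(1+A_0')H_0^+$, where $A_0'$ is of trace class and $1+A_0'$ is injective. The operator $A_0'$ can be chosen to depend smoothly on $A_0$ and $h$.
\end{lemma}

\noindent{\bf Proof.}
i) The sequence $GT^{-1}1$ is smooth in $(x,t)$ and all its derivatives are rapidly decreasing. So \eqref{Baker} may be differentiated. Since the $W_n$ are closed and independent of $(x,t)$, each derivative of $\psi$, divided by $g$, belongs to $V$.

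Put $p=-\frac32w_x$. Then $g^{-1}(\psi_t-B\psi)=O(z^{-1})$. There is also a unique function $q(x,t)$ such that $g^{-1}(L\psi-z^3\psi)=O(z^{-1})$. Since $V$ has no elements of negative order, both expressions vanish. Consequently $\psi_x/\psi\sim\chi$ and $\psi_t/\psi\sim\chi_x+\chi^2+\frac43p$. Now \eqref{chi} gives $w_t=-\frac23q$, and \eqref{w} gives \eqref{pq}.

The differential operator $L_t-[B,L]$ in $x$ annihilates $\psi$. The functions $g^{-1}\pa_x^j\psi$ have distinct orders, so this operator is zero.

ii) The space $V$ is replaced by $\gamma V$. This preserves the orders and replaces $w$ by $w+\gamma_1$.

iii) Write $h=h_++h_-$ with $h_\pm\in H_0^\pm$. The Toeplitz operator $\mathcal T=P_0^+e^h$ in $H_0^+$ has the inverse $e^{-h_+}P_0^+e^{-h_-}$. The Hankel operator $P_0^-e^h|_{H_0^+}$ is of trace class. We take $1+A_0'=e^h(1+A_0)\mathcal T^{-1}$.
\qed

\medskip

Note that the family $e^{-x_0z-t_0z^2}W$ has the frame $G(x_0,t_0)$ and the tau function $\tau(x_0+x,t_0+t)$.

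\section{The Cauchy problem}\label{S5}

Let $W$ be the family \eqref{Wn} for the initial data. The next lemma identifies the Floquet solution with the function $gf$.

\begin{lemma}\label{LI}
Fix $(x,t)$. Let $\Psi(\lambda)$ be an entire invertible $3\times3$ matrix such that
\begin{equation}\label{hyp}
g^{-1}\Psi(z^3)m(z)=(f_0,f_1,f_2)^\top,\qquad f_j=z^j(1+O(z^{-1})),
\end{equation}
as $z\to\infty$ in $\overline\Omega$. Then $\tau(x,t)\ne0$ and $f(x,t,\cdot)=f_0$.
\end{lemma}

\noindent{\bf Proof.}
The functions $f_j$ belong to $V$. Let $v\in V$. If all three cube roots $z$ of $\lambda$ lie in $\Omega$, then the three equations
$$
\bb(\lambda)\Psi(\lambda)m(z)=g(z)v(z),\qquad z^3=\lambda,
$$
define a holomorphic row vector $\bb$. We claim that $\bb$ is entire.

On $\Sigma_0$ we have $gv=\ba m$, so $\bb=\ba\Psi^{-1}$ extends to the large disc. On $\Sigma_n$, $n\ne0$, we also have $gv=\ba m$. Add to $\ba$ the vector $\big(g(\zeta)v(\zeta)-\ba m(\zeta)\big)l(\zeta)$, which is of Hardy class in $d_n$. By \eqref{left} the equality $gv=\ba m$ then holds at all three roots $\zeta,\omega\zeta,\omega^2\zeta$. So again $\bb=\ba\Psi^{-1}$ extends.

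By \eqref{hyp}, $\bb$ grows polynomially on the circles $|z|=\nu(j+\frac12)$, and hence it is a polynomial. Thus $v=\sum b_j(z^3)f_j$. The nonzero terms have nonnegative orders that are distinct modulo 3. Hence $S(x,t)=\N_0$, and Lemma \ref{LV} gives the result.
\qed

\medskip

\noindent{\bf Proof of Theorem \ref{T1}.}
By Lemma \ref{LD} i), the functions \eqref{pq} solve the system where $\tau\ne0$. By \eqref{lead}, the zeros of $\tau(\cdot,t)$ have finite order and hence are isolated. By \eqref{inv}, $e^{-z}W=\gamma W$ with $\gamma=\kappa e^{-z}$. So Lemma \ref{LD} ii) gives the periodicity in $x$.

Let $(p,q)$ be a smooth solution on $\T\times I$. We allow $I=\{0\}$, in which case only the first equation in \eqref{Lax} is used. The compatible system \eqref{Lax} for $(\psi,\psi_x,\psi_{xx})^\top$ has a fundamental matrix $\Phi(x,t,\lambda)$, entire in $\lambda$, with $\Phi(0,0,\lambda)=1$. The monodromy matrix of the shifted coefficients $(p,q)(x+\cdot,t)$ is $\Phi M\Phi^{-1}$. It has the eigenvector $\Phi m=(\psi,\psi_x,\psi_{xx})^\top$ with the eigenvalue $\kappa(z)$.

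The mean $p_0$ is conserved. So Lemma \ref{LFl} for the shifted coefficients gives
$$
\psi_x/\psi\sim\chi,\qquad \psi_{xx}/\psi\sim\chi_x+\chi^2,\qquad \psi_t/\psi\sim\chi_x+\chi^2+\tfrac43p
$$
as $z\to\infty$ in $\overline\Omega$, locally uniformly in $(x,t)$. Integrating from $(0,0)$ and using \eqref{chi}, we obtain \eqref{hyp} with $\Psi=\Phi(x,t,\cdot)$. Hence $\tau\ne0$ on $\R\times I$ and $\psi=gf$.

By \eqref{chi}, the series of $\psi_x/\psi$ determines $p$ and $q$. So Lemma \ref{LD} i) shows that they are given by \eqref{pq}. The case $I=\{0\}$ gives $\tau(x,0)\ne0$ and the initial condition.
\qed

\medskip

\noindent{\bf Remark.}
The characteristic function $D(\lambda,x,t)$ of the three-point problem at the points $x,x+1,x+2$, see \cite{BK21}, is the determinant formed by the first rows of the matrices $(\Phi M\Phi^{-1})^j$, $j=0,1,2$. Apply these rows to the three eigenvectors $\Phi m(\omega^jz)$. Since $\det\Phi=1$ and $\prod_jg(\omega^jz)=1$, we obtain
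$$
D(z^3,x,t)=D(z^3,0,0)\prod_{j=0}^2f(x,t,\omega^jz)
$$
for $z,\omega z,\omega^2z\in\Omega$. Thus \eqref{Baker} determines the motion of all three-point eigenvalues, including their collisions.

\section{Blow-up}\label{S6}

\subsection{Okamoto polynomials}
We use the theorem of Krein and Adler \cite{Ad}, see also \cite[Theorem 1.1]{GG}, in the following case. The Wronskian of the Hermite polynomials with degrees in a finite set $\cK\subset\{1,2,\dots\}$ has no real zeros iff every maximal block of consecutive integers in $\cK$ has even length.

\begin{lemma}\label{LQ}
i) If $a\ne b$, then $Q_{a,b}$ takes both signs in the half-plane $t<0$.

ii) If $r\ge1$, then $|Q_r(x,t)|\ge c(|x|+\sqrt{-t})^{r(r+1)}$ for $t\le0$ and some $c>0$. In the half-plane $t>0$ the polynomial $Q_r$ takes both signs.
\end{lemma}

\noindent{\bf Proof.}
We first show that the zeros of $Q_{a,b}(\cdot,t)$, $t<0$, are simple. Let $W_0$ be the closed span of $z^j$, $j\in S_{a,b}$, and let $W_n=H_n^+$ for $n\ne0$. This family is admissible and its tau function is entire in $(x,t)$. The space $V(0,0)$ is spanned by the same monomials, so Lemma \ref{LT} gives $\tau=cQ_{a,b}$. Hence $p=\frac32\pa_x^2\log Q_{a,b}$ solves $3p_{tt}+(p_{xx}+4p^2)_{xx}=0$.

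By homogeneity, the zeros have the form $x=\xi\sqrt{-t}$ and have constant multiplicity $k$. At such a zero the pole of order six in the equation has the coefficient $180k(k-1)$. Thus $k=1$.

The functions $j!\,h_j(x,-\frac12)$ are the Hermite polynomials. If $a\ne b$, then the largest element of $\cK_{a,b}$ is a block of length one. So $Q_{a,b}(\cdot,-\frac12)$ has a real simple zero, which proves i).

The set $\cK_{r,r}$ consists of pairs, so $Q_r\ne0$ for $t<0$. It corresponds to the partition $(r,r,\dots,1,1)$ of $r(r+1)$, and $Q_r(x,0)\ne0$ for $x\ne0$. Homogeneity gives the estimate. The conjugate partition $(2r,\dots,4,2)$ corresponds to $\cK_{0,r}$. Hence $Q_r(x,t)=\pm Q_{0,r}(x,-t)$, and i) gives the last assertion.
\qed

\subsection{Profiles}
We now consider the zeros of $\tau$ at the first blow-up time.

\medskip

\noindent{\bf Proof of Theorem \ref{T2}.}
We may assume that $\tau$ is real and positive on $\R\times[0,t_*)$. By Theorem \ref{T1}, the zeros of $\tau(\cdot,t_*)$ form a nonempty finite set modulo 1, and the solution is smooth near all other points of the line $t=t_*$.

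Let $x_0$ be one of these zeros and let $S(x_0,t_*)=S_{a,b}$. By \eqref{lead}, $cQ_{a,b}(x,t)$ is the limit of $\varepsilon^{-d}\tau(x_0+\varepsilon x,t_*+\varepsilon^2t)$ as $\varepsilon\downarrow0$, where $d$ is the weight of $Q_{a,b}$. So it does not change sign in $t<0$. Lemma \ref{LQ} gives $a=b=r\ge1$ and $d=r(r+1)$. Thus
$$
S(x_0,t_*)=\{-2r,-2r+3,\dots,r-3,r\}\cup\{r+1,r+2,\dots\}.
$$

Next we remove the Taylor term of weight $d+1$. The space $V(x_0,t_*)$ contains a function $v\sim z^{-2r}(1+v_1z^{-1}+\dots)$. Replace $W$ by $e^{-v_1/z}W$. This family has a frame: we conjugate $A_n$ for $n\ne0$ and use Lemma \ref{LD} iii) for $n=0$. By Lemma \ref{LD} ii), $p$ and $q$ do not change. The orders do not change either, and now $v_1=0$.

Suppose that $|\mu|=d+1$ and $c_\mu\ne0$. By Lemma \ref{LT} ii), $S_\mu$ is obtained from $S(x_0,t_*)$ by lowering one element by 1. This element must be $-2r+3j$ with $0\le j\le r$. The function $z^{3j}v$ has zero coefficient at $z^{-2r+3j-1}$. Subtracting a combination of the $z^{3i}v$, $i<j$, we also cancel its coefficients at $z^{-2r+3i}$, $i<j$. We obtain a nonzero element of $V$ that contains no powers from $S_\mu$. This contradicts Lemma \ref{LT} i).

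Therefore $\tau(x_0+x,t_*+t)=cQ_r(x,t)+\mathcal R(x,t)$, where $\mathcal R$ is smooth and its Taylor series starts with weight at least $d+2$. Taylor's formula gives $\pa_x^\alpha\pa_t^\beta\mathcal R=O(\varrho^{d+2-\alpha-2\beta})$. By Lemma \ref{LQ} ii),
$$
\pa_x^\alpha\pa_t^\beta\log\Big(1+\frac{\mathcal R}{cQ_r}\Big)=O(\varrho^{2-\alpha-2\beta}),\qquad t\le0.
$$
Substituting this into \eqref{pq} we obtain \eqref{prof} with all derivatives. The last two formulas of the theorem follow from the homogeneity of $Q_r$.
\qed

\subsection{Prescribed singularities}
We construct the coefficients at the moment of blow-up and solve backward in time.

\medskip

\noindent{\bf Proof of Theorem \ref{T3}.}
After a shift, all $x_j$ lie in $(0,1)$. Choose real 1-periodic functions $p,q$, smooth outside the points $x_j+\Z$, such that near each $x_j$
$$
p=-\frac{3r(r+1)}{2X^2},\qquad q=\frac{r(r+1)(2r+1)}{X^3},\qquad X=x-x_j,\quad r=r_j.
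$$
There $L=X^{-3}(X\pa+2r)(X\pa-r-1)(X\pa-r-2)$. Introduce the function
$$
F(\xi)=\xi^{-2r}\prod_{i\in\cK_{r,r}}(\xi\pa_\xi-i)\,e^\xi=\sum_{s\in S_{r,r}}F_s\xi^s.
$$
All these $F_s$ are nonzero, and $e^{-\xi}F(\xi)$ is a polynomial in $1/\xi$ with constant term 1. The identity
$$
\{0,1,2\}\cup(\cK_{r,r}+3)=\cK_{r,r}\cup\{0,3r+1,3r+2\}
$$
shows, by comparison of Laurent coefficients, that $y=F(zX)$ solves $Ly=z^3y$. The three solutions
$$
z^{-s}\sum_{i=0}^2\omega^{-is}F(\omega^izX),\qquad s=-2r,\ r+1,\ r+2,
$$
are entire in $\lambda=z^3$, meromorphic in $X$, and independent for every $\lambda$. So we can continue all solutions meromorphically through the points $x_j$. This defines $\Phi(x,\lambda)$ for $x\notin\bigcup(x_j+\Z)$ and $M(\lambda)$. They are entire in $\lambda$, real for real $\lambda$, and have determinant 1.

We check that Lemma \ref{LFl} and the asymptotics \eqref{Fl} remain valid. To the left of $x_j$ the formal solution equals $e^{x_jz}c_j(z)F(zX)$, where $c_j=1+O(z^{-1})$ is a formal series. We continue it through $x_j$ by the same formula. This gives a formal Floquet solution with an exponent $k=z+k_1z^{-1}+\dots$, and we put $p_0=-\frac32k_1$.

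Define $y_K$ near $x_j$ by truncating $c_j$, define it as before away from the $x_j$, and glue the two by a partition of unity. The two truncations agree up to an arbitrarily high power of $1/z$ in the gluing region. Near $x_j$ the function $y_K$ is an exact solution. So we obtain \eqref{sysv} on all of $[0,1]$, with an error term that vanishes near the $x_j$. Meromorphic continuation of $y$ corresponds to continuity of $v$. The rest of the proof of Lemma \ref{LFl} is unchanged.

Thus \eqref{Wn} defines a real admissible family satisfying \eqref{inv}. As in Section \ref{S5}, the zero set of its tau function and the functions \eqref{pq} are 1-periodic in $x$. By \eqref{Fl} and Lemma \ref{LI}, $\tau(x,0)\ne0$ for $x\in[0,1]\setminus\{x_1,\dots,x_J\}$.

Near $x_j$, formula \eqref{Fl} represents the first component of $\Phi m$ as
$$
\psi=e^{x_jz}\sum_{i=0}^2C_i(z)F(\omega^izX),\qquad C_0=1+O(z^{-1}),\quad C_1,C_2=O(z^{-1}).
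$$
The Laurent coefficient of $\psi$ at $X^s$ has the form $\ba(z^3)m(z)$ with an entire $\ba$. For $s\in S_{r,r}$ it equals $F_se^{x_jz}z^s(1+O(z^{-1}))$. Hence $S(x_j,0)\supset S_{r,r}$. Each of these two sets has as many negative elements as it has missing nonnegative ones, so they coincide.

By \eqref{lead} and Lemma \ref{LQ} ii), $(x_j,0)$ is an isolated zero of $\tau$ in the half-plane $t\le0$. By compactness and periodicity, $\tau$ has no zeros in some strip $-\varepsilon\le t<0$. In this strip \eqref{pq} is a real smooth periodic solution. It blows up at $t=0$ exactly at the points $x_j$, with the profiles $p^{[r_j]}$. It remains to shift the time.
\qed

\section{Global solutions}\label{S7}

\subsection{The Abelian integral}
Let the initial data be real. Let $Y$ be the normalization of the part of the spectral curve over the disc $|\lambda|<(R+1)^3$. It is a three-sheeted branched covering of this disc. Its outer part is parameterized by $z\mapsto(z^3,\kappa(z))$, $R-1<|z|<R+1$. Hence $Y$ is connected and has finite genus $\mathfrak g$, and $\Sigma_0$ bounds a relatively compact domain $Y_0\subset Y$. Complex conjugation acts on $Y$.

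For $n\ne0$ and $\zeta$ near $\pa d_n$ put
$$
\sigma_n(\zeta)=|n|e^{-\omega^2\zeta}\big(\kappa(\omega\zeta)-\kappa(\omega^2\zeta)\big).
$$
The sum and the product of $\kappa(\omega\zeta)$ and $\kappa(\omega^2\zeta)$ equal $\operatorname{Tr}M(\zeta^3)-\kappa(\zeta)$ and $1/\kappa(\zeta)$. So they are holomorphic in $d_n$, and the same is true of $\sigma_n^2$. Moreover, the function equal to $\pm\sigma_n$ on $\Sigma_n^\pm$ is linear in $\kappa(z)$ with coefficients holomorphic in $\overline{d_n}$. By \eqref{inv}, multiplication by it preserves $W_n$.

\begin{lemma}\label{LA}
Let $N$ be large enough. There is a function $\Theta=\Theta^*$, holomorphic near $\overline\Omega$, with the following properties.

i) The function $\eta=\Theta-z^2$ is bounded on $\overline\Omega$, and $\eta\sim\sum_{j\ge1}\eta_jz^{-j}$ as $z\to+\infty$.

ii) $\Re\Theta$ extends harmonically from a neighborhood of $\Sigma_0$ to $Y$. Thus $d\Theta$ extends to a holomorphic form on $Y$ with imaginary periods.

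iii) $\Theta=\alpha_n\pm(\beta_n\sigma_n+i\theta_n)$ on $\Sigma_n^\pm$, where $\alpha_n,\beta_n$ are bounded holomorphic functions in $d_n$ and $\theta_n\in\R$.
\end{lemma}

\noindent{\bf Proof.}
\emph{Step 1. The small circles.}
Consider the maps
$$
J_n(\alpha,\beta,c)=\alpha\pm(\beta\sigma_n+c)\quad\text{on }\Sigma_n^\pm,
$$
where $\alpha,\beta$ are of Hardy class in $d_n$ and $c\in\C$. By \eqref{asm},
$$
\sigma_n=i\sqrt3\,|n|\Big(\zeta-\nu n+\frac{2p_0}{3\nu n}\Big)+O(n^{-1}).
$$
Replace $\kappa$ by $e^{k_K}$ in the definition of $\sigma_n$. The resulting function is holomorphic in $d_n$ and has the same asymptotics there. So it is uniformly bounded below on $\pa d_n$ and has exactly one zero in $d_n$, which lies in the disc of half the radius. Hence Lemma \ref{Lgr} applies. If $N$ is large enough, then for all $|n|>N$ the map $J_n$ is injective and its range is the graph of an operator $\Gamma_n:H_n^+\to H_n^-$ with the estimates stated there.

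Since $\sigma_n^*=-e^{(\omega^2-\omega)\zeta}\sigma_n$, this range is invariant under $*$, and $*$ replaces $c$ by $-\bar c$. Thus $\Gamma_n$ commutes with $*$, and $c$ is imaginary for $*$-invariant elements.

\emph{Step 2. The large circle.}
Let $F$ be bounded and holomorphic in $|z|<R+1$. We claim that there is a unique function $\Gamma_0F$, holomorphic in $R-1<|z|\le\infty$ and vanishing at infinity, such that $\Re(F+\Gamma_0F)$ extends harmonically to $Y$.

Glue the domain $R-1<|z|\le\infty$ to $Y$ to obtain a compact surface $\widehat Y$. Let $\epsilon$ be a smooth function on the common annulus, equal to 1 near its inner boundary and to 0 near its outer boundary. The form $d{\star}d(\epsilon\Re F)$ has compact support in the annulus. Its integral is zero, because $\Re F$ has zero flux. So it equals $d{\star}dv$ for a real function $v$ on $\widehat Y$ with $v(\infty)=0$. Then $v-\epsilon\Re F$ is harmonic in $R-1<|z|\le\infty$, and $v+(1-\epsilon)\Re F$ is harmonic on $Y$. We take the first of these functions as $\Re\Gamma_0F$.

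Uniqueness holds because harmonic functions on $\widehat Y$ are constant. The operator $\Gamma_0$ is real-linear and commutes with $*$. By elliptic estimates, $\sup_{|z|\ge R}|\Gamma_0F|\le C\sup|F|$.

\emph{Step 3. A Fredholm equation.}
Consider the real Banach space of sequences $\phi=(\phi_n)_{|n|>N}$ with $\phi_n=\phi_n^*\in H_n^-$ and $\sum\|\phi_n\|<\infty$. Put
$$
\Theta=(1+\Gamma_0)(z^2+\cC\phi).
$$
Then $\Theta=\Theta^*$, property ii) holds, and $P_n^-\Theta=\phi_n$. We solve the equations
\begin{equation}\label{Fred}
\phi_n=\Gamma_nP_n^+\Theta,\qquad |n|>N.
\end{equation}
The right side is affine in $\phi$. Its linear part is compact, because the $\Gamma_n$ are compact with rapidly decreasing norms.

For any solution, the norms $\|\phi_n\|_\infty$ are rapidly decreasing and $\phi_n$ is holomorphic across $\Sigma_n$. Hence $\cC\phi=O(z^{-1})$ on $\overline\Omega$, and i) holds. Step 1 gives iii). By the Fredholm alternative it remains to show that the homogeneous equation, in which $z^2$ is omitted, has only the zero solution.

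For such a solution ii) and iii) hold and $\Theta\to0$ at infinity. Suppose that $\Re\Theta\not\equiv0$. Changing the sign if necessary, we may assume that it attains a positive maximum over $\overline\Omega$. Just inside $\Sigma_0$ it does not exceed this maximum, by ii). The same is true just inside $\Sigma_n^\pm$. Indeed, there $\Re\Theta\le\Re\alpha_n+|\Re(\beta_n\sigma_n)|$. The right side is a well defined subharmonic function in $d_n$, since $\sigma_n^2$ is holomorphic. On $\pa d_n$ it equals the larger of the two values of $\Re\Theta$.

Thus the harmonic function $\Re\Theta$ has an interior local maximum and is constant, which is a contradiction. So $\Theta=0$ and $\phi=0$.
\qed

\subsection{A compact phase space}
By iii), the function $\alpha_n\pm\beta_n\sigma_n$ is a bounded multiplier of $W_n$. So is its exponential, and therefore
\begin{equation}\label{rot}
e^{-s\Theta}W_n=e^{\mp is\theta_n}W_n,\qquad n\ne0,\quad s\in\R.
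\end{equation}
Here the upper and the lower signs refer to $\Sigma_n^+$ and $\Sigma_n^-$.

We next describe $W_0$. The eigenvector $m$ extends meromorphically to $Y$, since its entries are ratios of minors of $M-\kappa$. Let $Z\subset Y_0$ be the finite set of all points lying over those $\lambda$ where $M$ has a multiple eigenvalue or $m$ has a pole.

For an integer $e\ge1$ let $\cM$ be the space of functions holomorphic in $Y_0\setminus Z$, of Hardy class near $\Sigma_0$, and with poles of order at most $e$ at $Z$. We identify them with their boundary values. Let $\jet v\in\C^D$ be the list of the Laurent coefficients of $v$ of orders $-e,\dots,e-1$ at the points of $Z$. The map $\jet:\cM\to\C^D$ is onto, by interpolation on the open surface $Y$. Fix a linear right inverse $\iota$. Multiplication by holomorphic germs at $Z$ acts linearly on $\C^D$.

Take $e$ so large that
$$
\ker\jet\subset W_0\subset\cM.
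$$
The second inclusion is clear. For the first one, solve the equations $\ba(\lambda)m=v$ at the three points over $\lambda$ by Cramer's rule. The inverse matrix has at most power singularities over $Z$. So $\ba$ is holomorphic if $v$ vanishes on $Z$ to a high enough order. Thus
$$
W_0=\{v\in\cM:\jet v\in E_0\},\qquad E_0=\jet W_0.
$$
Let $\mathrm{Gr}$ be the Grassmannian of the subspaces of $\C^D$ of dimension $\dim E_0$.

By the Behnke--Stein theorem \cite[\S28]{Fo}, there are holomorphic forms $dI_1,\dots,dI_{2\mathfrak g}$ on $Y$ with the periods $2\pi i\delta_{jk}$ over a basis of $H_1(Y,\Z)$. Fix branches of their primitives near $\Sigma_0$ and near the points of $Z$. The branch near $\Sigma_0$ is single-valued, since $\Sigma_0$ is a boundary. For $\xi\in\R^{2\mathfrak g}$ and $E\in\mathrm{Gr}$ put $I_\xi=\sum\xi_jI_j$ and
$$
W_0(\xi,E)=e^{-I_\xi}\{v\in\cM:\jet(e^{-I_\xi}v)\in E\}.
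$$
If $\xi\in\Z^{2\mathfrak g}$, then $e^{I_\xi}$ is single-valued on $Y$. Hence $W_0(\xi,E)$ depends only on $E$ and on $\xi$ modulo $\Z^{2\mathfrak g}$.

By Lemma \ref{LA} ii), $\Theta=I_{\xi^0}+u$ near $\Sigma_0$, where $\xi^0\in\R^{2\mathfrak g}$ and $u$ is holomorphic on $Y$. Let $\Xi$ be the operator in $\C^D$ of multiplication by the germs of $I_{\xi^0}+u$ at $Z$. The substitution $v\mapsto e^{-su}v$ gives
\begin{equation}\label{big}
e^{-s\Theta}W_0(\xi,E)=W_0(\xi+s\xi^0,e^{-s\Xi}E).
\end{equation}

Introduce the compact metrizable space
$$
\gX=(\R/\Z)^{2\mathfrak g}\times\prod_{|n|>N}(\R/2\pi\Z)\times\mathrm{Gr}
$$
with the flow
$$
\gx=(\xi,\vartheta,E)\mapsto\gx^s=(\xi+s\xi^0,\vartheta+s\theta,e^{-s\Xi}E).
$$
Let $W(\gx)$ be the family consisting of $W_0(\xi,E)$ and $e^{\mp i\vartheta_n}W_n$, $n\ne0$. The initial family is $W(\gx_0)$, where $\gx_0=(0,0,E_0)$. By \eqref{rot} and \eqref{big},
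\begin{equation}\label{flow}
W(\gx^s)=e^{-s\Theta}W(\gx).
\end{equation}

\begin{lemma}\label{LX}
i) Near each point of $\gX$ the families $W(\gx)$ have frames such that $\tau(x,t;\gx)$ and all its derivatives in $(x,t)$ are continuous in $(x,t,\gx)$. They are Lipschitz in $E$, locally uniformly in all variables.

ii) The set $\gX_0$ of those $\gx$ for which $W(\gx)$ is real and admissible is closed, is invariant under the flow, and contains $\gx_0$. If $\gx\in\gX_0$, then $\tau(x,t;\gx^s)$ and $\tau(x,t+s;\gx)$ have the same zeros and define the same functions \eqref{pq}.

iii) Let $\gx\in\gX_0$ and let $\tau(\cdot,\cdot\,;\gx)$ have a zero. Then there is a segment in $\R^2$ on which $\tau(\cdot,\cdot\,;\gx')$ has a zero for every $\gx'\in\gX_0$ close to $\gx$.
\end{lemma}

\noindent{\bf Proof.}
i) For $n\ne0$ take the operators $e^{\mp i\vartheta_n}A_ne^{\pm i\vartheta_n}$. By dominated convergence they are continuous in $\vartheta$ in each of the norms $\sum|n|^K\|\cdot\|_1$.

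Let $n=0$. The space $E'=e^{I_\xi}E$ depends smoothly on $(\xi,E)$. Locally we can choose isomorphisms $\Pi:E_0\to E'$ that depend smoothly on $(\xi,E)$. The map $v\mapsto v+\iota(\Pi-1)\jet v$ is an isomorphism of $W_0$ onto $\{v\in\cM:\jet v\in E'\}$. It differs from the identity by a bounded operator of finite rank. Compose it with $1+A_0$ and apply Lemma \ref{LD} iii) with $h=-I_\xi$. We obtain an operator for $W_0(\xi,E)$ that is smooth in $(\xi,E)$ in the trace norm. Now i) follows from \eqref{tau}.

ii) By the proof of i), the orthogonal projections onto the spaces $W_n(\gx)$ are continuous in $\gx$. So $\gX_0$ is closed. It is invariant by \eqref{flow} and $\Theta=\Theta^*$. Since $W(\gx^s)=e^{-s\eta}e^{-sz^2}W(\gx)$, the last assertion follows from Lemma \ref{LD} ii).

iii) By \eqref{lead} and Lemma \ref{LQ}, there are points $\mathsf a,\mathsf b\in\R^2$ with $\tau(\mathsf a;\gx)/\tau(\mathsf b;\gx)<0$. For $\gx'\in\gX_0$ close to $\gx$ the function $\tau(\cdot\,;\gx')/\tau(\mathsf b;\gx')$ is real. It equals 1 at $\mathsf b$ and is negative at $\mathsf a$. So it vanishes on the segment $[\mathsf a,\mathsf b]$.
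\qed

\subsection{Large time asymptotics}
It remains to study the linear flow on $\gX$.

\medskip

\noindent{\bf Proof of Theorem \ref{T4}.}
Let $\gX_\infty\subset\gX_0$ be the compact invariant set of the limit points of $\gx_0^s$ as $s\to+\infty$. By Theorem \ref{T1} and Lemma \ref{LX} ii), $\tau(x,t;\gx_0^s)$ has no zeros for $t\ge-s$. By Lemma \ref{LX} iii), $\tau(\cdot,\cdot\,;\gx)$ has no zeros at all if $\gx\in\gX_\infty$. Hence each $\gx\in\gX_\infty$ defines a real smooth solution on $\R^2$. It is 1-periodic in $x$, being a locally uniform limit of periodic solutions.

Let $\mathfrak U\subset\gX$ be the open set where $\tau(x,0;\gx)\ne0$ for all $x\in[0,1]$. It contains $\gX_\infty$. By Lemma \ref{LX} i), formula \eqref{pq} at $t=0$ defines a continuous map
$$
\mathcal P:\mathfrak U\to C^k[0,1]^2,
$$
which is locally Lipschitz in $E$. Our solution is $(p,q)(\cdot,s)=\mathcal P(\gx_0^s)$.

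Consider the Pl\"ucker vector $v$ of $E_0$. Under the flow it becomes $v(s)=\sum_je^{b_js}v_j(s)$, where the $b_j$ are distinct eigenvalues of the generator in the exterior power of $\C^D$ and the $v_j\ne0$ are vector polynomials. Let $b=\max\Re b_j$. Let $d$ be the largest degree among the $v_j$ with $\Re b_j=b$. Keep only the indices $j$ with $\Re b_j=b$ and $\deg v_j=d$, and let $v_j^+$ be the leading coefficient of $v_j$. Then
\begin{equation}\label{Pl}
s^{-d}e^{-bs}v(s)=v_+(s)+O(s^{-1}),\qquad v_+(s)=\sum_je^{is\Im b_j}v_j^+.
\end{equation}
The $v_j^+$ are eigenvectors with distinct eigenvalues. So $|v_+(s)|$ is bounded below, and the flow maps $v_+(0)$ to $e^{bs}v_+(s)$.

The curve $s\mapsto(s\xi^0,s\theta,(s\Im b_j)_j)$ is a one-parameter subgroup of a compact torus. Hence it tends to the identity along some sequence $s\to+\infty$. By \eqref{Pl}, $v_+(0)$ is then the Pl\"ucker vector of a space $E_+\in\mathrm{Gr}$, and $\gx_+=(0,0,E_+)\in\gX_\infty$. The trajectory $\gx_+^s$ is the image of this subgroup under a continuous map of its closure into $\gX_\infty$. Therefore the solution
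$$
(p_+,q_+)(\cdot,s)=\mathcal P(\gx_+^s),\qquad s\in\R,
$$
is almost periodic with values in $C^k$. The points $\gx_0^s$ and $\gx_+^s$ have the same torus coordinates, and by \eqref{Pl} their distance in $\mathrm{Gr}$ is $O(s^{-1})$. Since $\gX_\infty$ is compact, the Lipschitz property of $\mathcal P$ gives \eqref{ap}.

Finally, let the spectral curve be nonsingular. By the Weierstrass division theorem, every holomorphic function on $Y$ is a polynomial in $\kappa$ of degree at most 2 with coefficients holomorphic in $\lambda$. So it preserves $W_0$. Consequently $e^{-I_\xi}W_0$ depends only on $\xi$ modulo $\Z^{2\mathfrak g}$, and $e^{-s\Theta}W_0=e^{-I_{s\xi^0}}W_0$. The above argument then applies with the spaces $e^{-I_\xi}W_0$ and without the factor $\mathrm{Gr}$. In this case $\gx_+=\gx_0$, so the solution itself is almost periodic and equals $(p_+,q_+)$.
\qed

\end{document}
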